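\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[T1]{fontenc}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{theoalph}{Theorem}
\renewcommand{\thetheoalph}{\Alph{theoalph}}
\newtheorem{proalph}[theoalph]{Proposition}
\newtheorem{coralph}[theoalph]{Corollary}
\theoremstyle{definition}
\newtheorem*{defi}{Definition}
\newtheorem{nota}[thm]{Notations}
\numberwithin{equation}{section}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\Bir}{\mathfrak{Bir}}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Exc}{Exc}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\PGL}{PGL}
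\DeclareMathOperator{\GL}{GL}

\begin{document}
\title{On the universality of the varieties of birational maps of $\mathbb{P}^n_\mathbb{C}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\geq 3$. We show that every variety defined over $\Qb$ occurs, Zariski locally and up to a product with an affine space, as an open subset of the variety of birational maps of $\PP^n_\CC$ of some degree $d$. These varieties therefore have arbitrary singularities, and irreducible components of arbitrary stable birational type.
\end{abstract}

\maketitle

\section{Introduction}

The birational maps of $\PP^n=\PP^n_\CC$ of degree $d$ form a quasi-projective variety $\Bir_d(\PP^n)$ defined over $\mathbb{Q}$ (\emph{see} \cite{BF}). Throughout, varieties are reduced but possibly reducible. To classify \textsc{Cremona} transformations is first of all to describe the irreducible components of $\Bir_d(\PP^n)$ and the way they meet.

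For $n=2$ the components correspond to homaloidal types and they are all rational (\cite{BCM}); their number is estimated in \cite{CCMMM}. For $n\geq 3$ the known classifications concern small degrees. \textsc{Pan}, \textsc{Ronga} and \textsc{Vust} treat $\Bir_2(\PP^3)$ (\cite{PRV}). Write $\mathrm{Bir}_{d,d'}(\PP^n)$ for the locus in $\Bir_d(\PP^n)$ where the inverse has degree $d'$. Starting from the tables of \textsc{Hudson} (\cite{Hudson}), \textsc{D\'eserti} and \textsc{Han} determine the components of $\mathrm{Bir}_{3,d'}(\PP^3)$ for $3\leq d'\leq5$ (\cite{DH}), and they exhibit several components of $\mathrm{Bir}_{4,4}(\PP^3)$ (\cite{DH2}). Recently \textsc{Grassi} and \textsc{Massarenti} found the nine components of $\Bir_2(\PP^4)$ (\cite{GM}). The lack of a uniform method is already pointed out in \cite{DH}. We prove that, when $d$ is allowed to grow, the answer is as complicated as it can be.

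\begin{defi}
A pointed variety $(V,v)$ is a \textbf{\textit{cylinder}} over a pointed variety $(Y,y)$ if, for some $N$, a Zariski neighbourhood of $v$ in $V$ is isomorphic to a Zariski neighbourhood of $(y,0)$ in $Y\times\mathbb{A}^N$, with $v$ corresponding to $(y,0)$.
\end{defi}

\begin{theoalph}\label{thmA}
Let $n\geq 3$, let $Y$ be a variety defined over $\Qb$, and let $y\in Y(\CC)$. There exist $d$ and $\psi\in\Bir_d(\PP^n)$ such that $(\Bir_d(\PP^n),\psi)$ is a cylinder over $(Y,y)$.

This happens for infinitely many $d$ if $n=3$, and for all sufficiently large $d$ if $n\geq4$.
\end{theoalph}

\begin{coralph}\label{corB}
Fix $n\geq 3$.
\begin{itemize}
\item[$\bullet$] Every singularity of a variety defined over $\Qb$ occurs, up to a smooth factor, on some $\Bir_d(\PP^n)$.
\item[$\bullet$] Every irreducible variety defined over $\Qb$ is stably birational to an irreducible component of some $\Bir_d(\PP^n)$, and of some $\mathrm{Bir}_{d,d'}(\PP^n)$. In particular these components need not be unirational.
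\item[$\bullet$] The group $\mathrm{Gal}(\Qb/\mathbb{Q})$ acts faithfully on the set of irreducible components of the varieties $\Bir_d(\PP^n)$, $d\geq1$.
\end{itemize}
\end{coralph}

Both hypotheses are necessary: the components are rational when $n=2$, and they are always defined over $\Qb$. The first item is \textsc{Murphy}'s law in the sense of \textsc{Vakil} (\cite{Vakil}), for reduced singularities.

Theorem \ref{thmA} is deduced from the universality theorem of \textsc{Mn\"ev} and \textsc{Sturmfels}, in the form given in \cite{LV}, and from the next two statements. We denote by $\Hilb(\PP^r)$ the \textsc{Hilbert} scheme with its reduced structure.

\begin{theoalph}\label{thmC}
Let $B\subset\PP^r$ be a smooth connected curve of positive genus, not contained in a plane. For infinitely many $d$ there is $\psi\in\Bir_d(\PP^3)$, a product of $r-1$ \textsc{de Jonqui\`eres} maps, such that $(\Bir_d(\PP^3),\psi)$ is a cylinder over $(\Hilb(\PP^r),B)$.
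\end{theoalph}

\begin{proalph}\label{propD}
Let $n\geq 4$ and $\varphi\in\Bir_k(\PP^{n-1})$. For all sufficiently large $d$ there is $\psi\in\Bir_d(\PP^n)$ such that $(\Bir_d(\PP^n),\psi)$ is a cylinder over $(\Bir_k(\PP^{n-1}),\varphi)$.
\end{proalph}

It is classical that every curve is birational to a base curve of a \textsc{de Jonqui\`eres} map of $\PP^3$ (\cite{Hudson,Pan1}). This alone says nothing about components, because these maps move in a rational family in which the curve is lost. We hold the curve in place by making it a base curve both of one map and of the inverse of another. The degree of the composition then drops, and we show that a deformation of constant degree must preserve the factorization together with the common curve. A chain of such maps records successive projections of $B$ to $\PP^3$, and hence the embedding of $B$ in $\PP^r$.

Changing an embedding one coordinate at a time by means of monoids is an idea of \textsc{Mella} and \textsc{Polastri} (\cite{MP}, \emph{see also} \cite{CCMRZ}), who use it to prove \textsc{Cremona} equivalences. The maps of Proposition \ref{propD} are the stellar maps of \textsc{Pan} (\cite{Pan2}). The new point is the control of \emph{all} deformations of these maps (Theorem \ref{thm:split}).

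\subsection*{Organization of the article}
Notations and elementary lemmas are collected in \S\ref{sec:def}. In \S\ref{sec:split} we prove that certain factorizations persist under deformation. This is applied in \S\ref{sec:three} to prove Theorem \ref{thmC}, and in \S\ref{sec:high} to prove Proposition \ref{propD}. In \S\ref{sec:univ} we pass from incidence varieties to curves, and conclude.

\section{Definitions, notations and first properties}\label{sec:def}

\subsection{Definitions and notations}

Let $f\colon X\dashrightarrow Y$ be a birational map between smooth projective varieties. We denote by $\Ind f$ its indeterminacy set, and by $\Exc f$ the complement of the largest open set on which $f$ is an open immersion. The \textbf{\textit{multiplicity}} of a \textsc{Cremona} map at a point, or along a subvariety, is the least multiplicity of its components, taken without common factor.

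Put $R=\CC[[t]]$ and $R_i=R/(t^i)$. An \textbf{\textit{arc}} through a point $v$ of a variety $V$ is a morphism $\Spec R\to V$ sending the closed point to $v$. We freely replace $t$ by one of its roots. We identify $X$ with the special fibre of $X_R$. A \textbf{\textit{deformation}} of $f$ is a birational $R$-map $f_t\colon X_R\dashrightarrow Y_R$ which is regular at the generic point of $X$ and induces $f$. An arc $\psi_t$ through $\psi\in\Bir_d(\PP^n)$ is a deformation of $\psi$ which is regular at all points of $\PP^n\smallsetminus\Ind\psi$. The corresponding assertion for $\psi_t^{-1}$ may fail, since the degree of the inverse may jump.

\begin{nota}\label{nota}
Let $n\geq3$. The coordinates of $\PP^n$ are $(x:z)$, with $x=(x_0,\ldots,x_{n-1})$. Set $p=(0:\cdots:0:1)$, and $\nu_w(x:z)=(x+zw:z)$ for $w\in\CC^n$.

For $k\geq1$ let $\pi\colon\Sigma_k=\PP(\OO\oplus\OO(k))\to\PP^{n-1}$, with coordinates $(x;s_0,s_1)$ such that $s=s_1/s_0$ has weight $k$ with respect to $x$. The fibres of $\pi$ and their tangent directions are called \textbf{\textit{vertical}}. One has $\HH^1(\Sigma_k,T_{\Sigma_k})=0$, since $n-1\geq2$. Through $(xs_0:s_1)$ the variety $\Sigma_1$ is the blow-up of $\PP^n$ at $p$, with exceptional divisor $E_p=\{s_0=0\}$. We use the same letter for a map on $\PP^n$ and its lift to $\Sigma_1$.

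Let $\Mat_\delta$ be the space of matrices $A=\left(\begin{smallmatrix}a&b\\c&e\end{smallmatrix}\right)$ where $a$, $b$, $c$, $e$ are forms in $x$ of degrees $\delta-1$, $\delta$, $\delta-k-1$, $\delta-k$. Put
\[
M=cz+e,\qquad N=az+b,\qquad M'=as_0-cs_1,\qquad N'=es_1-bs_0 .
\]
If $\det A\neq0$, the formula $s=N/M$ defines a birational map $j_A\colon\Sigma_1\dashrightarrow\Sigma_k$ over $\PP^{n-1}$, with inverse $z=N'/M'$. We set
\[
\Gamma_A=\{M=N=0\}\subset\Sigma_1,\qquad\Gamma'_A=\{M'=N'=0\}\subset\Sigma_k ,
\]
where $M$ and $N$ are homogenized in $(s_0,s_1)$. For $k=1$, $j_A$ is the \textsc{de Jonqui\`eres} map $(xM:N)$.
\end{nota}

Outside $\{\det A=0\}$ the map $j_A$ is an isomorphism. Over the smooth points of the scheme $\{\det A=0\}$ it is an elementary transformation: it blows up $\Gamma_A$, and contracts the strict transform of $\pi^{-1}\{\det A=0\}$ onto $\Gamma'_A$.

\subsection{First properties}

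\begin{lem}\label{lem:reg}
Let $f_t$ be a deformation of $f\colon X\dashrightarrow Y$, and let $x\in X\smallsetminus\Ind f$. If $f_t$ is regular at the generic point of each prime divisor of $X$ through $x$, then $f_t$ is regular at $x$. If moreover $x\notin\Exc f$, then $f_t$ is an open immersion near $x$.
\end{lem}

\begin{proof}
Embed $Y$ in a projective space and write $f_t$ with coprime elements of the factorial ring $\OO_{X_R,x}$. By assumption their reductions modulo $t$ are coprime. They define $f$, so one of them is a unit. If $x\notin\Exc f$, then $f_t$ is birational and \'etale at $x$.
\end{proof}

\begin{lem}\label{lem:open}
Let $\Phi\colon T\to V$ be a morphism of varieties and $\tau\in T$. Assume that $\Phi$ is injective near $\tau$, that $d_\tau\Phi$ is injective, and that every arc through $\Phi(\tau)$ lifts, after extracting a root of $t$, to an arc through $\tau$. Then $\Phi$ is an open immersion near $\tau$.
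\end{lem}

\begin{proof}
The map $\widehat{\OO}_{V,\Phi(\tau)}\to\widehat{\OO}_{T,\tau}$ is onto because $d_\tau\Phi$ is injective. Its source is reduced, so any non-zero element is non-zero on some arc, and the map is injective. Thus $\Phi$ is \'etale and injective near $\tau$.
\end{proof}

The next lemma is standard (\emph{compare} \cite{Horikawa}).

\begin{lem}\label{lem:blow}
Let $\sigma\colon X\to P$ be the blow-up of a smooth projective variety along a smooth subvariety $C$ of codimension $2$. Any flat deformation $\mathcal{X}$ of $X$ over $R_i$ is the blow-up of a flat deformation of $P$ along a flat deformation of $C$. This is compatible with isomorphisms of deformations and with reduction modulo powers of $t$.
\end{lem}

\begin{proof}
The normal bundle of the exceptional divisor $E$ has no cohomology, so $E$ lifts uniquely to a Cartier divisor $\mathcal{E}$. As $R^1\sigma_*\OO_X=R^1\sigma_*\OO_X(-E)=0$, the sheaves $\sigma_*\OO_{\mathcal X}$ and $\sigma_*\OO_{\mathcal X}(-\mathcal E)$ define flat deformations of $P$ and $C$. The second sheaf generates $\OO_{\mathcal X}(-\mathcal E)$ by \textsc{Nakayama}'s lemma. The resulting morphism from $\mathcal X$ to the blow-up is an isomorphism modulo $t$, hence an isomorphism.
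\end{proof}

\begin{lem}\label{lem:bounded}
Let $\mathcal F$ be a bounded family of irreducible curves of $\Sigma_k$, and let $\Delta$ be a non-zero form in $x$. Let $\delta$ be large, and let $\mathcal A\subset\Mat_\delta$ be a linear subspace containing all the matrices divisible by $\Delta$. For general $A\in\mathcal A$, any curve of $\mathcal F$ lying in $\{M'=0\}$ is vertical or lies in $\{\Delta s_0=0\}$.
\end{lem}

\begin{proof}
On any other curve the sections $\Delta a_1s_0$, with $\deg a_1=\delta-1-\deg\Delta$, span a space of dimension at least $\delta-\deg\Delta$. To contain this curve thus imposes more than $\dim\mathcal F$ conditions on $A$.
\end{proof}

\section{Deformations of a composition}\label{sec:split}

In \S\ref{ss:inv} and \S\ref{ss:vertex}, $\psi_t$ is an arc through $\psi\in\Bir_d(\PP^n)$, and $\mathcal G\subset\PP^n_R\times_R\PP^n_R$ is the closure of its graph.

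\subsection{The inverse map}\label{ss:inv}

\begin{lem}\label{lem:inv}
Let $S\subset\PP^n$ be a prime divisor at whose generic point $\psi_t^{-1}$ is not regular, and let $\eta$ be a general point of $S$.
\begin{enumerate}
\item The set $\Ind\psi$ contains a rational curve through $\psi^{-1}(\eta)$.
\item If $\psi$ has multiplicity at most $\mu$ outside a finite set, then $S$ contains a rational curve of degree at most $\mu$ through $\eta$.
\end{enumerate}
\end{lem}

\begin{proof}
By Lemma \ref{lem:reg}, the second projection of $\mathcal G$ is an isomorphism near any point of the target outside $\Exc\psi^{-1}$. Hence $S$ is a component of $\Exc\psi^{-1}$. We may assume that $\eta$ lies on no other component, and that $\eta\notin\Ind\psi^{-1}$. If $(x,\eta)\in\mathcal G$ then $x\in\Ind\psi$; otherwise $\psi$ and $\psi^{-1}$ would be inverse local isomorphisms at $x$ and $\eta$.

(1) We may take $\eta$ on a general line $\ell$. Write $\psi_t^{-1}$ with coprime forms over $R$. They vanish at $\eta$, and have finitely many common zeros on the regular surface $\ell_R$. So the restriction of $\psi_t^{-1}$ to $\ell_R$ is not regular at $\eta$. Resolve it by blowing up points. The tree of rational curves over $\eta$ is not contracted, and it meets the strict transform of $\ell$. Its image therefore contains a rational curve $\Theta$ through $\psi^{-1}(\eta)$. As $\Theta\times\{\eta\}\subset\mathcal G$, one has $\Theta\subset\Ind\psi$.

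(2) Choose $x\in\Theta$ with $x\neq\psi^{-1}(\eta)$ and $m=\mult_x\psi\leq\mu$. In an affine chart, and for a general vector $\mathbf v$, one has $\psi(x+y\mathbf v)=y^m\xi+O(y^{m+1})$ with $\xi\neq0$. The point $(x,[\xi])$ is on the graph of $\psi$, so $[\xi]\neq\eta$.

Take coordinates such that $\eta=(1:0:\cdots:0)$. Since $(x,\eta)\in\mathcal G$, there is an arc $x_t$ through $x$ such that $\psi_t(x_t)$ is non-zero and tends to $\eta$ in $\PP^n$. Write
\[
\psi_t(x_t+y\mathbf v)=(f_0(y),\ldots,f_n(y)),\qquad f_i\in R[y].
\]
For $\gamma>0$ let $w_i(\gamma)$ be the order in $t$ of $f_i(t^\gamma y)$, and let $w=\min_{i>0}w_i$. These functions are continuous and piecewise linear with rational coefficients. For large $\gamma$ one has $w_0<w$. For small $\gamma$ the term $t^{m\gamma}y^m\xi$ dominates, so $w\leq w_0$.

Let $\gamma$ be the largest solution of $w_0=w$, and let $\overline f_i$ be the reduction of $t^{-w(\gamma)}f_i(t^\gamma y)$. As $w(\gamma)\leq m\gamma$, the $\overline f_i$ have degree at most $m$. Some $\overline f_i$ with $i>0$ is non-zero. Comparing the right derivatives of $w_0$ and $w$ at $\gamma$, one sees that $\overline f_0$ has strictly smaller order at $y=0$ than the other $\overline f_i$. So the $\overline f_i$ parametrize a rational curve $\Theta'$ through $\eta$, of degree at most $m$. By construction $\{x\}\times\Theta'\subset\mathcal G$. Since $x\in\Ind\psi$, this forces $\Theta'\subset\Exc\psi^{-1}$, and hence $\Theta'\subset S$.
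\end{proof}

\subsection{Persistence of the vertex}\label{ss:vertex}

Consider the following condition on $\psi$.
\begin{itemize}
\item[(A1)] For some $\mu$, the map $\psi$ has multiplicity at most $\mu$ outside $p$ and $\mult_p\psi>(n-1)\mu$; moreover $\psi$ sends $E_p$ birationally onto a hypersurface which is not covered by rational curves of degree at most $\mu$.
\end{itemize}

\begin{lem}\label{lem:vertex}
If {\rm(A1)} holds, there is $w_t\in tR^n$ such that $\psi_t\circ\nu_{w_t}^{-1}$ has multiplicity $m=\mult_p\psi$ along the constant section $p$.
\end{lem}

\begin{proof}
Let $\ell$ be a general line through $p$; it meets $\Ind\psi$ only at $p$. Let $\widetilde\ell\subset\mathcal G$ be the graph of $\psi|_\ell$. Its point over $p$ is $(p,\eta)$, with $\eta$ general in $\psi(E_p)$. By Lemma \ref{lem:inv}(2) the second projection of $\mathcal G$ is a local isomorphism at $(p,\eta)$. The first projection is a local isomorphism at the other points of $\widetilde\ell$. So $\mathcal G$ is smooth over $R$ along $\widetilde\ell$, and near $\widetilde\ell$ its special fibre is isomorphic to a neighbourhood of a fibre of $\Sigma_1$.

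The normal bundle of $\widetilde\ell$ is thus trivial. Consequently $\widetilde\ell$ deforms to a free rational curve $\widetilde\ell_t$ in the smooth locus $G$ of the geometric generic fibre of $\mathcal G$, and the deformations of $\widetilde\ell_t$ cover a dense subset of $G$ (\cite[II.1.7 and II.3]{Kollar}). These curves have bidegree $(1,d-m)$ and anticanonical degree $2$.

On $G$, let $\sum a_EE$ be the ramification divisor of the first projection, and let $\sum b_EE$ be the divisor defined by the base ideal of $\psi_t$. Their degrees on $\widetilde\ell_t$ are $n-1$ and $m$, and their supports do not contain $\widetilde\ell_t$. As $m>(n-1)\mu$, some $E$ satisfies $E\cdot\widetilde\ell_t>0$ and $b_E>\mu a_E$.

The multiplicity of $\psi_t$ along the centre of $E$ in $\PP^n$ is then larger than $\mu$. Indeed, extract $E$ by blowing up its successive centres, near their generic points. Then $b_E=\sum n_im_i$ and $a_E\geq\sum n_i$, where the $n_i$ are positive integers and the successive multiplicities $m_i$ do not increase.

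By semicontinuity only finitely many points of the generic fibre have multiplicity larger than $\mu$. So the centre of $E$ is a point $p_t$. All deformations of $\widetilde\ell_t$ meet $E$, hence project to lines through $p_t$. A general line through $p_t$ is therefore sent to a curve of degree $d-m$, that is $\mult_{p_t}\psi_t=m$. Finally the limit of $p_t$ belongs to $\ell\cap\Ind\psi=\{p\}$.
\end{proof}

\subsection{Gluing}

\begin{defi}
Two birational maps $u\colon X\dashrightarrow Y$ and $v\colon X\dashrightarrow Y'$ between smooth projective varieties are \textbf{\textit{transverse}} if $Z=\Exc u\cap\Exc v$ has codimension at least $2$ and if, at the generic point of each component of $Z$ of codimension $2$, both maps are regular and $\ker du\cap\ker dv=0$.
\end{defi}

\begin{lem}\label{lem:glue}
Let $u$, $v$ be transverse, and let $f_t$ be a deformation of $v\circ u^{-1}$. Assume that $f_t$ is regular at the generic points of the prime divisors of $u(X\smallsetminus\Exc u)$, and $f_t^{-1}$ at those of $v(X\smallsetminus\Exc v)$.

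Then there are compatible flat deformations $\mathcal X_i$ of $X$ over $R_i$, and compatible liftings $u_i\colon\mathcal X_i\smallsetminus\Ind u\to Y_{R_i}$ and $v_i\colon\mathcal X_i\smallsetminus\Ind v\to Y'_{R_i}$ of $u$ and $v$, such that $v_i=f_t\circ u_i$. The pull-backs by $u_i$ and $v_i$ of line bundles of $Y$ and $Y'$ extend, with their sections, to $\mathcal X_i$.
\end{lem}

\begin{proof}
By Lemma \ref{lem:reg} we can glue $u(X\smallsetminus\Exc u)_{R_i}$ and $v(X\smallsetminus\Exc v)_{R_i}$ by means of $f_t$. This gives a flat deformation $\mathcal X_i^\circ$ of $X\smallsetminus Z$. The two charts define $u_i$ and $v_i$. By the same lemma these are regular on $\mathcal X_i^\circ$ outside $\Ind u$ and $\Ind v$ respectively.

We show by induction on $i$ that $\mathcal X_i^\circ$ is trivial on $\Omega\smallsetminus Z$ for every affine open set $\Omega\subset X$. Granting this for $i$, the lifting $\mathcal X_{i+1}^\circ$ differs from the trivial one by a class
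\[
\xi\in\HH^1(\Omega\smallsetminus Z,T_X)=\HH^0\big(\Omega,\mathcal H^2_Z(T_X)\big).
\]
Since $T_X$ is locally free, $\mathcal H^2_Z(T_X)$ has no non-zero section supported in codimension at least $3$. To prove that $\xi=0$ we may thus assume that $\Omega$ is a small neighbourhood of the generic point of a component of $Z$ of codimension $2$.

By transversality there are then functions $h_1,\ldots,h_{\dim X}$ on $\Omega$, each pulled back from an open subset of $Y$ or of $Y'$, whose differentials trivialize the cotangent bundle. Using $u_{i+1}$ or $v_{i+1}$ we lift $h_l$ to a function on $\mathcal X_{i+1}^\circ$ over $\Omega\smallsetminus Z$. Its reduction modulo $t^i$ extends to $\Omega_{R_i}$, and so it also lifts to the trivial deformation over $R_{i+1}$. The obstructions to lifting this reduction to the two deformations differ by $\xi(h_l)\in\HH^1(\Omega\smallsetminus Z,\OO)$. Hence $\xi(h_l)=0$ for all $l$, and $\xi=0$.

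The direct image on $X$ of the structure sheaf of $\mathcal X_i^\circ$ therefore defines a flat deformation $\mathcal X_i$. Sections of line bundles on $\mathcal X_i$ extend across subsets of codimension $2$. In particular $u_i$ extends to $\mathcal X_i\smallsetminus\Ind u$.

Let $\mathcal N$ be a line bundle on $Y$. Its pull-back by $f_t^{-1}$ extends to the regular scheme $Y'_R$. Using the second chart, we extend $u_i^*\mathcal N$ to the complement of $Z'=\Ind u\cap\Exc v$. By transversality $Z'$ has codimension at least $3$, so $\HH^1(\Omega\smallsetminus Z',\OO)=0$ for $\Omega$ affine. Our line bundle is thus trivial on $\Omega\smallsetminus Z'$ as soon as its reduction modulo $t$ is, and it extends to $\mathcal X_i$. The same arguments apply to $v_i$.
\end{proof}

\subsection{Persistence of the factorization}

Let $\chi\colon\Sigma_k\dashrightarrow\PP^n$ be a birational map, given by sections without common divisor of a line bundle $\mathcal L$. Let $A\in\Mat_\delta$ have a reduced determinant, and put $\psi=\chi\circ j_A$. Let $C'$ be either empty, or a smooth connected subvariety of codimension $2$ of $\Sigma_k$ contained in $\Gamma'_A\cap\Ind\chi$. Let $\sigma\colon X\to\Sigma_k$ be the blow-up of $C'$, with exceptional divisor $E$, and set
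\[
u=j_A^{-1}\circ\sigma\colon X\dashrightarrow\Sigma_1,\qquad v=\chi\circ\sigma\colon X\dashrightarrow\PP^n .
\]

\begin{defi}
The triple $(\chi,A,C')$ is \textbf{\textit{admissible}} if $\psi$ satisfies (A1) and if
\begin{itemize}
\item[(A2)] each prime divisor contracted by $u$ is sent onto a non-uniruled subvariety of codimension $2$ which is not contained in $E_p$;
\item[(A3)] $u$ and $v$ are transverse.
\end{itemize}
\end{defi}

\begin{thm}\label{thm:split}
If $(\chi,A,C')$ is admissible, every arc through $\psi$ in $\Bir_{\deg\psi}(\PP^n)$ can be written
\[
\psi_t=\chi_t\circ j_{A_t}\circ\nu_{w_t},
\]
where $\chi_t\in\HH^0(\mathcal L)^{n+1}\otimes R$, $A_t\in\Mat_\delta\otimes R$ and $w_t\in R^n$ reduce to $\chi$, $A$ and $0$. Moreover $C'$ has a flat deformation $C'_t\subset\Gamma'_{A_t}$ on which the components of $\chi_t$ vanish.
\end{thm}

\begin{proof}
Take $w_t$ as in Lemma \ref{lem:vertex}. The lift $f_t$ of $\psi_t\circ\nu_{w_t}^{-1}$ to $(\Sigma_1)_R$ is regular at the generic point of every prime divisor of $\Sigma_1$.

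Let $D\not\subset\Exc v$ be a prime divisor of $X$. We claim that $f_t^{-1}$ is regular at the generic point of $v(D)$. If $D\not\subset\Exc u$ this follows from Lemma \ref{lem:reg}. Otherwise, by (A2), $\psi^{-1}$ contracts $v(D)$ onto a non-uniruled subvariety of codimension $2$, which is necessarily a component of $\Ind\psi$. No rational curve of $\Ind\psi$ passes through its general point, and this point is not $p$. The claim follows from Lemma \ref{lem:inv}(1).

So Lemma \ref{lem:glue} applies. By Lemma \ref{lem:blow} and the rigidity of $\Sigma_k$, the $\mathcal X_i$ are the reductions of the blow-up of $(\Sigma_k)_R$ along a flat deformation $C'_t$ of $C'$. Since $\HH^1(X,\OO_X)=0$, a line bundle on $\mathcal X_i$ is determined by its restriction to $X$.

Now $v^*\OO(1)=\sigma^*\mathcal L\otimes\OO(-mE)$ with $m\geq1$. Hence $v_i$ is given by sections of $\mathcal L$ over $R_i$ which vanish on $C'_t$ modulo $t^i$. They are unique up to a common unit of $R_i$, and in the limit they give $\chi_t$.

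In the same way, pull back by $u_i$ the coordinates $x_l$, $s_0$, $s_1$ of $\Sigma_1$. In the limit we get deformations of the linear forms $x_l$, and deformations $M'_t$, $N'_t$ of $M'$, $N'$ which vanish on $C'_t$. After acting on $(\Sigma_k)_R$ by an element of $\GL_n(R)$ we may assume that the $x_l$ are not deformed. Then $M'_t$ and $N'_t$ define $A_t$. The equality $\chi_t=f_t\circ j_{A_t}^{-1}$ holds modulo every power of $t$, so it holds.
\end{proof}

\section{\textsc{Cremona} transformations of $\PP^3$}\label{sec:three}

In this section Notations \ref{nota} are used with $n=3$ and with the bundle $\Sigma_1$ only.

\subsection{\textsc{De Jonqui\`eres} maps with prescribed base curves}

Let $B$ be a smooth connected curve of positive genus. Consider two embeddings $(x:z)$ and $(x:z')$ of $B$ in $\PP^3\smallsetminus\{p\}$, given by sections of one line bundle, with non-planar images $C$ and $C'$. Assume that $x$ sends $B$ birationally onto a nodal plane curve; we write $\Delta$ both for this curve and for its equation. We then call $(C,C')$ a \textbf{\textit{pair of lifts}}. Set
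\[
\mathcal A_\delta(C,C')=\{A\in\Mat_\delta\ \vert\ C\subset\Gamma_A,\ C'\subset\Gamma'_A\},
\]
and define $\mathcal A_\delta(C,\emptyset)$ and $\mathcal A_\delta(\emptyset,C')$ by keeping only one of the two conditions. These three linear spaces contain all the matrices divisible by $\Delta$.

\begin{lem}\label{lem:dim}
The entries $c$ of the matrices of $\mathcal A_\delta(C,C')$ are exactly the forms of degree $\delta-2$ which vanish at the nodes of $\Delta$. For $\delta\geq\deg\Delta+2$ the dimensions of the three spaces depend only on $\delta$, on $\deg\Delta$ and on the genus of $B$.
\end{lem}

\begin{proof}
A matrix belongs to $\mathcal A_\delta(C,C')$ if and only if
\[
e=-cz,\qquad a=cz',\qquad b=-czz'\qquad\text{on }B.
\]
As $z$ separates the two points above a node, the first equation forces $c$ to vanish at the nodes. Conversely, if $c$ vanishes at the nodes, the three right-hand sides descend to $\Delta$, and they determine $e$, $a$, $b$ modulo $\Delta$. Similarly, for $\mathcal A_\delta(C,\emptyset)$ (resp. $\mathcal A_\delta(\emptyset,C')$) the entries $a$, $c$ (resp. $c$, $e$) are arbitrary forms vanishing at the nodes, and they determine the other two modulo $\Delta$. Finally the nodes impose independent conditions on forms of degree at least $\deg\Delta-3$.
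\end{proof}

\begin{defi}
A \textbf{\textit{marked map}} is a pair $(\varphi,C')$, where $\varphi\in\mathrm{Bir}(\PP^3)$ and $C'\subset\PP^3$ is a smooth connected non-planar curve of positive genus, such that either $\varphi$ is linear or
\begin{itemize}
\item[$\bullet$] $C'\subset\Ind\varphi$, and $\varphi$ does not contract the exceptional divisor of the blow-up of $C'$;
\item[$\bullet$] $d\varphi$ does not vanish identically along any surface.
\end{itemize}
\end{defi}

\begin{pro}\label{pro:step}
Let $(\varphi,C')$ be a marked map in general position with respect to $p$. Put $d=\deg\varphi$ and $m=\mult_{C'}\varphi$, and let $(C,C')$ be a pair of lifts. For $\delta$ large and $A$ general in $\mathcal A_\delta(C,C')$, the map $\psi=\varphi\circ j_A$ has the following properties.
\begin{enumerate}
\item[(a)] One has $\det A=\Delta\Delta^*$, where $\Delta^*$ is a smooth curve and $\deg\Delta^*>\deg\Delta$.
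\item[(b)] The components of $\psi$ are the $\varphi_i(xM,N)/\Delta^m$, and $\deg\psi=d\delta-m\deg\Delta>10d$. The multiplicity of $\psi$ is $\deg\psi-d$ at $p$, and at most $5d$ elsewhere.
\item[(c)] The triple $(\varphi,A,C')$, or $(\varphi,A,\emptyset)$ if $\varphi$ is linear, is admissible.
\item[(d)] The pair $(\psi,C)$ is a marked map and $\mult_C\psi=d-m\geq1$. On the blow-up of $C$, $\psi$ is regular along the general fibre of the exceptional divisor.
\end{enumerate}
\end{pro}

\begin{proof}
\emph{Position of $p$.} Let $\widetilde\varphi$ be the lift of $\varphi$ to the blow-up of $C'$, let $E$ be the exceptional divisor, and let $W=\Exc\widetilde\varphi$. If $\varphi$ is linear nothing is blown up, and $E=W=\emptyset$. Since $(\varphi,C')$ is marked, there is a closed set $W_1\subset W$ of dimension at most $1$ containing $\Ind\widetilde\varphi$, $W\cap E$ and the zeros of $d\widetilde\varphi$. These sets do not depend on $p$.

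Let $W_2$ be the closure of the set of $y\in W\smallsetminus W_1$ such that the line $(yp)$ is tangent to $\ker d_y\widetilde\varphi$. Let $Q$ be the strict transform of the cone over $C'$ with vertex $p$. For $p$ general:
\begin{enumerate}
\item[(i)] $p\notin W\cup C'$, the projection of $C'$ from $p$ is birational onto a nodal curve $\Delta$, and none of the finitely many fibres of $E$ contained in $W$ lies over a node;
\item[(ii)] $\dim W_2\leq1$, and $Q$ contains no curve of $W_1\cup W_2$.
\end{enumerate}
Only (ii) needs an argument. A given point is not on $Q$ when $p$ is general, which settles the case of $W_1$. For $y\in W\smallsetminus W_1$ the lines through $y$ tangent to $\ker d_y\widetilde\varphi$ lie in a plane, and only finitely many of them meet the non-planar curve $C'$. The pairs $(y,p)$ such that $(yp)$ is tangent to $\ker d_y\widetilde\varphi$ thus form a set of dimension at most $4$. Those for which $(yp)$ also meets $C'$ form a set of dimension at most $3$. This gives (ii).

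\smallskip

\emph{Proof of} (a). The equations in the proof of Lemma \ref{lem:dim} show that $\Delta$ divides $\det A$. For general $A$ the curve $\{c=0\}$ is smooth and $\gcd(a,c)=1$. Adding $\Delta e_1$ to $e$ and $\Delta b_1$ to $b$ adds $ae_1-cb_1$ to $\Delta^*$. By \textsc{Bertini}'s theorem the general $\Delta^*$ is smooth outside the finite set $\{a=c=0\}$. It is not singular at these points either, since $dc\neq0$ there. Its degree is $2\delta-2-\deg\Delta$.

Let $Q^*$ be the strict transform of the cone over $\Delta^*$, and let $\Gamma^*$ be the component of $\Gamma'_A$ which dominates $\Delta^*$. For $\delta$ large and $A$ general we have in addition:
\begin{enumerate}
\item[(iii)] no fibre of $E$ contained in $W$ lies over $\Delta^*$, and no curve of $W_1\cup W_2$ dominates $\Delta^*$;
\item[(iv)] $\Gamma^*\not\subset W\cup E_p$, and the component of $\Gamma_A$ which dominates $\Delta^*$ is not in $E_p$.
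\end{enumerate}
Indeed the general $c$ does not vanish at a given smooth point of $\Delta$, so varying $b_1$ moves $\Delta^*$ off this point. The second half of (iii) holds because $\deg\Delta^*$ is large. For a point outside the cone over $\Delta$, lying on $\Gamma'_A$ imposes two independent conditions on $A$; so $\Gamma'_A$ meets $W\smallsetminus Q$ in a finite set. The assertions about $E_p$ hold because $c$ does not vanish identically on $\Delta^*$.

\smallskip

\emph{Proof of} (b). The forms $M$ and $N$ are coprime because $\det A$ is reduced. A common factor of the $\varphi_i(xM,N)$ thus defines a surface which $j_A$ contracts into $\Ind\varphi$. Now $j_A$ contracts only $\{M=0\}$ and the cones over $\Delta^*$ and $\Delta$, onto $p$, $\Gamma^*$ and $C'$ respectively. By (i) and (iv) the greatest common divisor is $\Delta^m$. A general line through $p$ is mapped isomorphically onto itself by $j_A$, and then to a curve of degree $d$ by $\varphi$. This gives the multiplicity at $p$.

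Write $\varphi_0=\sum g_l(x)z^l$ and $\varphi_0(xM,N)=\sum f_l(x)z^l$, with $0\leq l\leq d$. As binary forms of degree $d$, the second is the transform of the first by $A$. Transforming again by the adjugate matrix shows that $(\det A)^dg_l$ belongs to the ideal $(f_0,\ldots,f_d)$. By (a), $\det A$ has multiplicity at most $3$ everywhere. So at each point of $\PP^2$ this ideal has order at most $4d$. It is unchanged by a translation of $z$. Hence $\varphi_0(xM,N)$ has multiplicity at most $5d$ at every point other than $p$.

\smallskip

\emph{Proof of} (c). For (A1) take $\mu=5d$. The map $j_A$ sends $E_p$ birationally onto the irreducible surface $\{M'=0\}$. This surface passes through $p$, so it is not contracted by $\varphi$. If its image were covered by curves of degree at most $5d$, it would itself be covered by curves of degree at most $5d\deg\varphi^{-1}$. This contradicts Lemma \ref{lem:bounded}.

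The set $\Exc u$ is contained in the union of $Q$, $Q^*$ and the fibres of $E$ over the singular points of $\Delta\Delta^*$. The images of $Q$ and $Q^*$ are birational to $\Delta$ and $\Delta^*$, which are not rational, and they are not contained in $E_p$. This is (A2).

On the other hand $\Exc v$ is the disjoint union of $E_p$ and $W$. As $Q$ and $Q^*$ meet $E_p$, the sets $\Exc u$ and $\Exc v$ have no common surface. Let $\Theta$ be a common irreducible curve. By (i) and (iii) it is neither a line through $p$ nor a fibre of $E$, so it lies in $Q$ or $Q^*$ and dominates $\Delta$ or $\Delta^*$. By (iv) $u$ is regular at its generic point. There $\ker du$ is vertical, because $u$ commutes with the projection to $\PP^2$. If $\Theta\subset E_p$, then $v$ is regular along $\Theta$ and $\ker dv$ is the tangent plane of $E_p$. If $\Theta\subset W$, then $\Theta\not\subset W_1\cup W_2$ by (ii) and (iii). In both cases $v$ is regular at the generic point of $\Theta$, and $dv$ does not kill the vertical direction. This is (A3).

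\smallskip

\emph{Proof of} (d). Over the generic point of $\Delta$, the map $j_A$ identifies the exceptional divisor of the blow-up of $C$ with $Q$. The surface $Q$ is not contracted by $v$, and it meets $\Ind v$ in a finite set by (ii). Along $C$ the least order of the $\varphi_i(xM,N)$ is therefore $d$, while $\Delta$ has order $1$. So $\mult_C\psi=d-m$, which is positive since $\varphi$ is birational.

A surface of $\PP^3$ either corresponds under $u$ to a divisor of $X$, along which $dv\neq0$, or is a cone which $j_A$ contracts onto a curve not contained in $\Exc\varphi$. Along such a cone $d\psi$ has generic rank $2$.
\end{proof}

\subsection{General description of the family}\label{ss:family}

Let $B\subset\PP^r$ be as in Theorem \ref{thmC}, and put $q=r-2\geq1$.

\subsubsection{The base point}
Let $\psi_0=\mathrm{id}$, and let $\rho'_1=(x^1,z'_1)$ be four general linear forms on $\PP^r$. For $k=1,\ldots,q+1$ suppose that $\psi_{k-1}$ and $\rho'_k=(x^k,z'_k)$ are given. Choose successively
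\begin{itemize}
\item[$\bullet$] a general linear form $z_k$; with $\rho_k=(x^k,z_k)$, the curves $C_k=\rho_k(B)$ and $C'_k=\rho'_k(B)$ form a pair of lifts of a curve $\Delta_k$;
\item[$\bullet$] a large integer $\delta_k$ and a general $A_k\in\mathcal A_{\delta_k}(C_k,C'_k)$;
\item[$\bullet$] a general $\alpha_k\in\GL_4$.
\end{itemize}
Then set $\psi_k=\psi_{k-1}\circ j_{A_k}\circ\alpha_k$ and $\rho'_{k+1}=\alpha_k^{-1}\rho_k$. By (d), Proposition \ref{pro:step} applies to $(\psi_{k-1},C'_k)$ at every step. The degree $d_k$ of $\psi_k$ and its multiplicity $m_k$ along $C'_{k+1}$ satisfy
\[
d_0=1,\quad m_0=0,\qquad d_k=d_{k-1}\delta_k-m_{k-1}\deg B,\qquad m_k=d_{k-1}-m_{k-1}.
\]
The three forms $x^1$ together with $z_1,\ldots,z_q$ are coordinates on $\PP^r$. From now on these coordinates, the $\delta_k$ and the $\alpha_k$ are fixed.

\subsubsection{A normalization}
Let $\mathrm U$ be the group of linear automorphisms $\theta(x,z)=(\kappa x,\lambda z+l(x))$, where $\kappa$, $\lambda$ are scalars. It acts on matrices by $(M,N)\mapsto(\kappa M,\lambda N+lM)$, and $j_{\theta A}=\theta\circ j_A$.

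For each $k$ fix a point $o$ in an affine chart of $\PP^2$ at which neither $\det A_k$ nor the entry $c$ of $A_k$ vanishes. Call $A\in\Mat_{\delta_k}$ \textbf{\textit{normalized}} if $c(o)$, $b(o)$ and the $1$-jet of $a$ at $o$ are the same as for $A_k$. The condition that $\theta A$ be normalized is a system of five linear equations in the five coefficients of $(\kappa,\lambda,l)$. It is non-degenerate when $c(o)\det A(o)\neq0$: the homogeneous system gives $\kappa=0$, then $\lambda=l(o)=0$, then $l=0$. Hence:
\begin{itemize}
\item[$\bullet$] two normalized matrices near $A_k$ in the same $\mathrm U$-orbit are equal;
\item[$\bullet$] a deformation of $A_k$ over $R$ or $R_2$ is normalized by a unique element of $\mathrm U(R)$ or $\mathrm U(R_2)$, which reduces to the identity.
\end{itemize}

\subsubsection{The parameter space}
We now let the data vary, keeping the same letters. Given $B\in\Hilb(\PP^r)$ and $w_1,\ldots,w_{q+1}\in\CC^3$, put $\rho_1=(x^1,z_1)$ and
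\[
\rho'_{k+1}=(\nu_{w_k}\alpha_k)^{-1}\rho_k=(x^{k+1},z'_{k+1}),\qquad\rho_{k+1}=(x^{k+1},z_{k+1}).
\]
Define $C_k$ for $k\leq q$, $C'_k$ for $k\geq2$, and $\Delta_k$ as above. Let $T$ be the variety of tuples $(B,\beta,w_1,\ldots,w_{q+1},A_1,\ldots,A_{q+1})$ such that $\beta\in\PGL_4$, the $A_k$ are normalized, and
\[
C_k\subset\Gamma_{A_k}\quad(1\leq k\leq q),\qquad C'_k\subset\Gamma'_{A_k}\quad(2\leq k\leq q+1).
\]
Let $\tau\in T$ be the base point, where $\beta=\mathrm{id}$ and $w_k=0$. We shrink $T$ around $\tau$ whenever needed.

By Lemma \ref{lem:dim} the incidence conditions define a vector bundle over an open subset of $\Hilb(\PP^r)\times\PGL_4\times\mathbb A^{3q+3}$. The five normalizing functionals are independent on the matrices divisible by $\Delta_k$. So $T$ is a bundle of affine spaces, and $(T,\tau)$ is a cylinder over $(\Hilb(\PP^r),B)$.

For a point of $T$ put
\[
\psi_0=\beta,\qquad\psi_k=\psi_{k-1}\circ j_{A_k}\circ\nu_{w_k}\alpha_k .
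\]
We claim that $\psi_k$ defines a morphism $T\to\Bir_{d_k}(\PP^3)$, and that it has multiplicity at least $m_k$ along $C'_{k+1}$ if $1\leq k\leq q$. For $k=1$ this is clear. For $k\geq2$ the map $j_{A_k}$ contracts the cone over $\Delta_k$ onto $C'_k$. By induction the components of
\begin{equation}\label{eq:comp}
\psi_{k-1}(xM_k,N_k)/\Delta_k^{m_{k-1}}
\end{equation}
are thus forms of degree $d_k$. Their coefficients are regular on $T$, and they are coprime at $\tau$, hence near $\tau$. If $k\leq q$ they have multiplicity at least $d_{k-1}-m_{k-1}$ along $C_k$. This proves the claim. Note that the forms \eqref{eq:comp} have degree at most $d_{k-1}$ in $z$.

\subsection{Openness of the family}

As $d_{q+1}$ tends to infinity with $\delta_{q+1}$, the following statement implies Theorem \ref{thmC}.

\begin{thm}\label{thm:open}
The morphism $\psi_{q+1}\colon T\to\Bir_{d_{q+1}}(\PP^3)$ is an open immersion near $\tau$.
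\end{thm}

\begin{proof}
We check the three hypotheses of Lemma \ref{lem:open}.

\smallskip

$\bullet$ \emph{Lifting of arcs.} Start with an arc $\psi_{q+1,t}$. For $k=q+1,\ldots,1$ apply Theorem \ref{thm:split} to $\psi_{k,t}\circ\alpha_k^{-1}$, and normalize the matrix by an element of $\mathrm U(R)$. We get
\[
\psi_{k,t}=\psi_{k-1,t}\circ j_{A_{k,t}}\circ\nu_{w_{k,t}}\alpha_k ,
\]
where $\psi_{k-1,t}$ is an arc in $\Bir_{d_{k-1}}(\PP^3)$ and $A_{k,t}$ is normalized. For $k\geq2$ we also get a deformation $C'_{k,t}\subset\Gamma'_{A_{k,t}}$ of $C'_k$ on which $\psi_{k-1,t}$ vanishes. For $k\leq q$ set $C_{k,t}=\nu_{w_{k,t}}\alpha_k(C'_{k+1,t})$. This is a deformation of $C_k$ contained in the base locus of $\psi_{k-1,t}\circ j_{A_{k,t}}$.

Let us show, by increasing induction on $k\leq q$, that $C_{k,t}\subset\Gamma_{A_{k,t}}$, that the map $\psi_{k-1,t}\circ j_{A_{k,t}}$ has multiplicity at least $m_k$ along $C_{k,t}$, and that $C_{k,t}$ and $C'_{k,t}$ have the same projection to $\PP^2_R$ if $k\geq2$. The case $k=1$ is clear, since $\psi_{0,t}$ is linear.

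Let $k\geq2$, and let $\Delta_t$ be the equation of the projection of $C'_{k,t}$. It divides $\det A_{k,t}$, and by induction the components of our map are given by \eqref{eq:comp} over $R$. In the local ring of $\PP^3_R$ at the generic point of $C_k$, the elements $t$, $M_{k,t}$, $N_{k,t}$ form a regular system of parameters. Let $J=(M_{k,t},N_{k,t})$. The identity $\det A=aM-cN$ and Proposition \ref{pro:step}(a) give $\Delta_t\in J\smallsetminus J^2$. So the components \eqref{eq:comp} belong to $J^{m_k}$. By Proposition \ref{pro:step}(d) their initial forms, with coefficients in the residue field, have no common zero on $\PP^1$. By \textsc{Nakayama}'s lemma they generate an ideal with radical $J$. Thus $J$ is the ideal of $C_{k,t}$ in this local ring, and the three assertions follow.

For $2\leq k\leq q$ the smooth $R$-curves $C_{k,t}$ and $C'_{k,t}$ are both normalizations of $\{\Delta_t=0\}$, so they are isomorphic over $\PP^2_R$. We obtain isomorphisms
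\[
C_{1,t}\simeq C'_{2,t}\simeq C_{2,t}\simeq\cdots\simeq C_{q,t}
\]
which respect the line bundles $\OO(1)$. The four coordinates of $C_{1,t}$ and the last coordinates of $C_{2,t},\ldots,C_{q,t}$ define a morphism $C_{1,t}\to\PP^r_R$. Modulo $t$ it is the embedding of $B$, so it is an embedding. Its image, together with $\psi_{0,t}$, the $w_{k,t}$ and the $A_{k,t}$, is the required arc of $T$.

\smallskip

$\bullet$ \emph{Injectivity.} By Proposition \ref{pro:step} and semicontinuity we may assume the following at all points of $T$: $p\notin\Ind\psi_{k-1}$; each $\psi_k$ has multiplicity less than $d_k/2$ along every curve; and $\det A_k/\Delta_k$ is a smooth curve of degree larger than $\deg\Delta_k$. Suppose that two points of $T$, the second written with tildes, satisfy $\psi_k=\widetilde\psi_k$ for some $k\geq1$.

The map $\psi_k$ has multiplicity at least $d_k-d_{k-1}$ at $(\nu_{w_k}\alpha_k)^{-1}(p)$. Two distinct such points would span a line of multiplicity at least $d_k-2d_{k-1}>d_k/2$. So $w_k=\widetilde w_k$, and $\psi_{k-1}=\widetilde\psi_{k-1}\circ\theta$ with $\theta=j_{\widetilde A_k}\circ j_{A_k}^{-1}$. The map $\theta$ is given by a matrix with coprime entries. Let us prove that its determinant is constant.

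Otherwise let $h$ be a local equation of one of its components. Over the discrete valuation ring of this component there are fibre coordinates in which $\theta$ is $\widetilde y=h^gy$, with $g\geq1$. Put $d=d_{k-1}$ and write $\psi_{k-1}=\sum_{l=0}^df_ly^l$, where the vector $f_l$ has valuation $v_l$ and $\min v_l=0$. The corresponding valuations for $\widetilde\psi_{k-1}$ are
\[
\widetilde v_l=v_l-gl-\min_i(v_i-gi)\geq0 .
\]
The multiplicity of $\psi_{k-1}$ along $\{h=0,\ y=\infty\}$ is $v_i+d-i$ for some $i$. That of $\widetilde\psi_{k-1}$ along $\{h=\widetilde y=0\}$ is $\widetilde v_l+l$ for some $l$. Their sum is at least $d$. This is clear if $l\geq i$, and if $l<i$ it follows from $\widetilde v_l\geq g(i-l)-v_i$. But each multiplicity is less than $d/2$ (it is zero if the curve lies in $E_p$), a contradiction.

So $\theta\in\mathrm U$. The normalization gives $A_k=\widetilde A_k$, and then $\psi_{k-1}=\widetilde\psi_{k-1}$. By decreasing induction $\psi_{q+1}$ determines $\beta$, the $w_k$ and the $A_k$. Next, $A_k$ determines $\Delta_k$, the curves $C_k$ and $C'_k$ above it, and their isomorphism over $\PP^2$. As in the previous step, these data determine $B$.

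\smallskip

$\bullet$ \emph{The differential.} Consider a tangent vector at $\tau$, that is a point of $T$ over $\CC[\varepsilon]/(\varepsilon^2)$, such that $\psi_{k,\varepsilon}=\psi_k$ for some $k\geq1$. Write $w_{k,\varepsilon}=\varepsilon w$, and let $f(x,z)$ be the vector of components of $\psi_k\circ\alpha_k^{-1}$. Then $f(x-\varepsilon zw,z)$ has degree at most $d_{k-1}$ in $z$. So the derivation $\partial_w$ kills the coefficient of $z^{d_{k-1}}$ in $f$. This coefficient maps $E_p$ onto a surface, hence $w=0$.

It follows that
\[
j_{A_k}\circ j_{A_{k,\varepsilon}}^{-1}=\psi_{k-1}^{-1}\circ\psi_{k-1,\varepsilon}.
\]
This infinitesimal deformation of the identity is a rational vector field on $\PP^3$. By the left-hand side it is regular outside $\Exc j_{A_k}^{-1}$, and by the right-hand side it is regular outside $\Exc\psi_{k-1}$. All the surfaces contracted by $j_{A_k}^{-1}$ contain $p$, whereas $p\notin\Exc\psi_{k-1}$. So the field is regular everywhere. It is vertical, hence comes from the \textsc{Lie} algebra of $\mathrm U$. The normalization gives $A_{k,\varepsilon}=A_k$, and then $\psi_{k-1,\varepsilon}=\psi_{k-1}$.

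Thus, if $\psi_{q+1}$ is constant to first order, so are $\beta$, the $w_k$ and the $A_k$. For $k\leq q$ the scheme $\Gamma_{A_k}$ coincides with $C_k$ at the generic point of $C_k$, so $C_{k,\varepsilon}=C_k$. Identify $B_\varepsilon$ with the trivial deformation of $B$ by means of $\rho_1$. If $\rho_k$ is constant on it and $k<q$, then so is $x^{k+1}$. Then $\rho_{k+1}$ is constant as well, because $C_{k+1}\to\PP^2$ is unramified. All the coordinates $x^1,z_1,\ldots,z_q$ are therefore constant, and $B_\varepsilon=B$.
\end{proof}

\section{\textsc{Cremona} transformations of $\PP^n$, $n\geq4$}\label{sec:high}

Let $\varphi\in\Bir_k(\PP^{n-1})$, and let $\chi=(\varphi(x)s_0:s_1)\colon\Sigma_k\dashrightarrow\PP^n$. For $\delta$ large and $A$ general in $\Mat_\delta$, put
\[
\psi=\chi\circ j_A=(\varphi_0M:\cdots:\varphi_{n-1}M:N)\in\Bir_\delta(\PP^n).
\]

\begin{lem}\label{lem:stellar}
The triple $(\chi,A,\emptyset)$ is admissible.
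\end{lem}

\begin{proof}
The hypersurface $\{N=0\}$ is smooth outside $p$, and $\mult_p\psi=\delta-1$. The image of $E_p$ is $\chi(\{M'=0\})$, a hypersurface which is not covered by lines by Lemma \ref{lem:bounded}. So (A1) holds with $\mu=1$.

By \textsc{Bertini}'s theorem $D=\{\det A=0\}$ is reduced and irreducible, and $\Gamma_A$, $\Gamma'_A$ are smooth and irreducible. Neither is contained in $\{s_0=0\}$, and both dominate $D$. One has $\Exc u=\pi^{-1}(D)$, and this divisor is contracted onto $\Gamma_A$. By adjunction the canonical bundle of $\Gamma_A$ is $\pi^*\OO(2\delta-k-n-1)$, which has sections. This gives (A2).

Finally $\Exc v=\{s_0=0\}\cup\pi^{-1}(\Exc\varphi)$, and $D$ contains no component of $\Exc\varphi$ or of $\Ind\varphi$. So $\Exc u\cap\Exc v$ has codimension $2$, and $v$ is regular at the generic points of its components. So is $u$, because $\Ind u=\Gamma'_A$ is not one of these components. At these points $\ker du$ is vertical, while $v$ maps the fibres isomorphically onto lines. This gives (A3).
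\end{proof}

\begin{proof}[Proof of Proposition \ref{propD}]
Represent the maps near $\varphi$ by forms with one fixed coefficient equal to $1$. Near $(\varphi,[A],0,0)$ consider the morphism
\[
\begin{aligned}
\Bir_k(\PP^{n-1})\times\PP(\Mat_\delta)\times\CC^n\times\CC^n&\longrightarrow\Bir_\delta(\PP^n),\\
(\varphi,[A],w,w')&\longmapsto\nu_{w'}\circ(\varphi M:N)\circ\nu_w .
\end{aligned}
\]
It is enough to check the hypotheses of Lemma \ref{lem:open}.

By Theorem \ref{thm:split} an arc through $\psi$ is of the form $\chi_t\circ j_{A_t}\circ\nu_{w_t}$. The components of $\chi_t$ are $f_i(x)s_0+\kappa_is_1$, where $\deg f_i=k$ and $\kappa_i\in R$; here $\kappa_n$ is a unit and the other $\kappa_i$ lie in $tR$. Hence $\chi_t=\nu_{w'_t}\circ(\varphi_ts_0:f_ns_0+\kappa_ns_1)$, with $\varphi_t$ reducing to $\varphi$. The map $\varphi_t$ is birational because $\chi_t$ is. Replacing $N_t$ by $f_nM_t+\kappa_nN_t$, we get a lift of the arc.

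A map near $\psi$ has only finitely many points of multiplicity at least $2$. It therefore has at most one point of multiplicity at least $\delta-1$, and this determines $w$. The images of the general lines through this point are lines through $\nu_{w'}(p)$, which determines $w'$. Then $M$ is the greatest common divisor of the $\varphi_iM$. So our morphism is injective.

Consider a tangent vector in the kernel of the differential, and denote derivatives by dots. The coefficient of $z^2$ in the last component gives $\partial_{\dot w}a=0$, so $\dot w=0$. For some scalar $\lambda$ we then have
\[
\dot\varphi_iM+\varphi_i\dot M+\dot w'_iN=\lambda\varphi_iM\quad(0\leq i<n),\qquad\dot N=\lambda N .
\]
If $\dot w'\neq0$, then $\varphi$ is constant on $\{M=0\}$, which dominates $\PP^{n-1}$; this is absurd. So $\dot w'=0$. It follows that $\dot M$ is proportional to $M$, and $\dot\varphi$ to $\varphi$. Thus $\dot\varphi=0$ and $\dot A=\lambda A$.
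\end{proof}

\section{Relations with incidence varieties}\label{sec:univ}

It remains to pass from an arbitrary variety to a \textsc{Hilbert} scheme of curves. For singularity types this is done in \cite{Vakil}. We need a Zariski local version, which we prove along similar lines. The first lemma adapts an argument of \textsc{Fantechi} and \textsc{Pardini} (\cite{FP}).

\begin{lem}\label{lem:section}
Let $X\subset\PP^r$ be smooth and connected, with $\dim X\geq2$ and $\HH^1(X,\OO_X)=0$. For $l$ large and $D\in|\OO_X(l)|$ smooth, $(\Hilb(\PP^r),D)$ is a cylinder over $(\Hilb(\PP^r),X)$.
\end{lem}

\begin{proof}
The pairs $(X',D')$ with $D'\in|\OO_{X'}(l)|$ form a projective bundle over a neighbourhood of $X$ in the \textsc{Hilbert} scheme. We show that $(X',D')\mapsto D'$ is injective and \'etale near $(X,D)$, before passing to reduced structures. Injectivity holds for $l>\deg X$, by \textsc{B\'ezout}'s inequality.

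Consider a deformation of the pair over an \textsc{Artin} ring, and a lifting of $D$ over a small extension. Locally $X$ is cut out by part of a regular sequence defining $D$. So $X$ has local liftings which contain the lifting of $D$, and they form a torsor under $N_{X/\PP^r}(-l)$. For $l$ large $\HH^0$ and $\HH^1$ of this bundle vanish, so there is exactly one global lifting. On it the lifting of $D$ is a relative Cartier divisor, of class $\OO(l)$ because $\HH^1(X,\OO_X)=0$.
\end{proof}

\begin{pro}\label{pro:hilb}
Let $Y$ be a variety defined over $\Qb$, and let $y\in Y(\CC)$. There is a smooth connected non-planar curve $B\subset\PP^r$ of positive genus such that $(\Hilb(\PP^r),B)$ is a cylinder over $(Y,y)$.
\end{pro}

\begin{proof}
An \emph{incidence scheme} parametrizes distinct labelled points $p_i$ and distinct labelled lines $\ell_j$ of $\PP^2$, with prescribed incidences and non-incidences, the first four points being the standard frame. We use the following form of the universality theorem (\cite[\S1 and \S2.1]{LV}): if $\mathcal Y$ is an affine scheme of finite type over $\mathbb Z$, then each point of $\mathcal Y$ is in the image of an open subscheme of some $\mathcal Y\times\mathbb A^s$ which is isomorphic to an incidence scheme. The lines include the six lines of the frame.

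We may assume $Y$ affine. It is then open and closed in $\mathcal Y_\CC$ for such a $\mathcal Y$. So some reduced complex incidence scheme $I$, suitably pointed, is a cylinder over $(Y,y)$. Let $T$ be the product of $I$ with the variety of tuples $(\zeta_j)$ of distinct points of $\PP^1$, one for each line, the first three being $0$, $1$, $\infty$. Fix $\tau\in T$ above the base point of $I$.

To a point of $T$ associate the threefold $X$ obtained from $\PP^2\times\PP^1$ by blowing up, one after the other, the curves $\{p_i\}\times\PP^1$ and then the strict transforms of the curves $\ell_j\times\{\zeta_j\}$. Polarize it as follows. Start with $\OO(1,1)$. At each blow-up $\sigma$, with exceptional divisor $E$, replace the polarization $L'$ by $L=2h\sigma^*L'-E$, where $h$ is a fixed integer such that $h\sigma^*L'-E$ is ample near $\tau$.

The curves of degree $1$ for $L$ are exactly the fibres of $E$. An isomorphism between two of our polarized threefolds therefore descends, step by step, to an automorphism of $\PP^2\times\PP^1$ respecting the labelled centres. This automorphism is the identity.

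Take a multiple of the final polarization which is very ample and has no higher cohomology, and trivialize its bundle of sections near $\tau$. We get a morphism $T\times\PGL_{r+1}\to\Hilb(\PP^r)$, which is injective by what precedes. Its differential at $(\tau,\mathrm{id})$ is injective too. Indeed, by Lemma \ref{lem:blow}, a trivialization of a first order deformation of $X$ descends to a vector field on $\PP^2\times\PP^1$. This field preserves the frame and $0$, $1$, $\infty$, so it is zero.

Now consider an arc of $\Hilb(\PP^r)$ through $X$. By Lemma \ref{lem:blow} and \textsc{Grothendieck}'s existence theorem, the corresponding family is an iterated blow-up of $(\PP^2\times\PP^1)_R$ along deformations of the centres. These have the same numerical classes as before. The first ones are therefore of the form $\{p_{i,t}\}\times\PP^1$. The others are the strict transforms of curves $\ell_{j,t}\times\{\zeta_{j,t}\}$, where the line $\ell_{j,t}$ contains the same marked points as $\ell_j$. After an automorphism of $(\PP^2\times\PP^1)_R$ these data form an arc of $T$. The polarizations agree because $\HH^1(X,\OO_X)=0$, so the two embeddings differ by an element of $\PGL_{r+1}(R)$.

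By Lemma \ref{lem:open}, $(\Hilb(\PP^r),X)$ is a cylinder over $(Y,y)$. Apply Lemma \ref{lem:section} twice; the intermediate surface has $\HH^1(\OO)=0$ by \textsc{Kodaira} vanishing. For sections of large degrees the resulting curve is connected, spans $\PP^r$, and has positive genus.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
A cylinder over a cylinder over $(Y,y)$ is a cylinder over $(Y,y)$. Proposition \ref{pro:hilb} and Theorem \ref{thmC} give the case $n=3$. Proposition \ref{propD} gives the other cases by induction on $n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corB}]
The first item is immediate. If $Y$ is irreducible, the map $\psi$ of Theorem \ref{thmA} lies on a single component $V$ of $\Bir_d(\PP^n)$, and $V$ is birational to $Y\times\mathbb A^N$. The degree $d'$ of the inverse is constant on a dense subset of $V$ which is open in $\Bir_d(\PP^n)$. The closure of this subset in $\mathrm{Bir}_{d,d'}(\PP^n)$ is a component birational to $V$.

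Let $g\neq1$ be in $\mathrm{Gal}(\Qb/\mathbb Q)$. Take for $Y$ an elliptic curve over $\Qb$ whose $j$-invariant is not fixed by $g$. The \textsc{Albanese} varieties of smooth projective models of $V$ and $g(V)$ are $Y$ and $g(Y)$, which are not isomorphic. Hence $g(V)\neq V$.
\end{proof}

\end{document}
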